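\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{condition}{Condition}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\title{Sparsifying Markov Chains While Preserving All Hitting Times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a random walk can be made sparse without disturbing its one-way hitting times. Consider an irreducible Markov chain on $n$ states, reversible or not, whose expected hitting times are at most $T$. It can be reweighted onto $O(n\eps^{-2}\log^4 n\log^2(2T))$ of its transitions so that the stationary distribution is unchanged and every expected hitting time is preserved within a factor $1\pm\eps$. With high probability, the same random chain solves any fixed boundary value problem to accuracy $\eps$ at every state. Undirected and Eulerian graphs with polynomially bounded weights therefore have hitting-time sparsifiers of nearly linear size. A lower bound of order $n\log T$ shows that the dependence on $T$ cannot be removed: with unrestricted weights, even a factor of two requires $\Omega(n^2)$ edges.
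\end{abstract}

\section{Introduction}

Many questions about a network ask how long a random walk takes to get from one place to another. Expected hitting times are used to rank recommendations, to measure centrality and to build features for graph learning; see \citet{Haris2025} and \citet{Velingker2022}. When the network is dense, one would like to answer these questions on a much smaller one.

The standard tool for this purpose is a sparsifier, a reweighted subgraph that approximates the original. Sparsifiers are known for distances \citep{Peleg1989}, for cuts \citep{Benczur1996} and for the Laplacian quadratic form \citep{ST2011}.

However, the available guarantees stop short of hitting times. A spectral sparsifier preserves the commute time between two vertices, which is the sum of the hitting times in the two directions. One of the two terms can be negligible next to the other. A walk goes from a leaf to its neighbor in one step, while the commute time is twice the number of edges. A small relative error in the sum says nothing about the smaller term.

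Stronger notions have been developed for directed graphs, but they also measure error by quadratic forms, and they can be attained with a number of edges that does not depend on the weights. We show below that no notion with the latter property can preserve hitting times. To our knowledge, it has been open whether sparsifiers for one-way hitting times exist, even for unweighted undirected graphs.

In this paper we construct such sparsifiers for every irreducible Markov chain. Their size is nearly linear in the number of states whenever the largest hitting time is polynomial. The construction repeatedly shifts probability around a short random cycle of unimportant transitions. Two facts make it work. First, few transitions are important for any target at all, even after we count rare transitions into regions from which the target is hard to reach. Second, for a fixed start and target, the influences of all the cycles add up to a polylogarithmic multiple of the hitting time.

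Although hitting times are our main concern, the same chain preserves other quantities. For any fixed set of terminal states, it approximates the probability of each outcome of the stopped walk from every starting state. This gives a guarantee at each vertex for escape probabilities and for label propagation.

We then ask how small a sparsifier can be. We exhibit undirected graphs with hitting times at most $T$ that need order $n\log T$ edges, and families whose hitting times cannot be stored in fewer than order $n\log T$ bits. Up to the exponents, the largest hitting time thus determines the worst-case cost of sparsification.

Two lines of work are closest to ours. The first constructs sparsifiers. \citet{SS2011} sample edges by effective resistance, and \citet{BSS2012} attain $O(n/\eps^2)$ edges. \citet{Dinitz2015} introduce sparsifiers that need only preserve resistances, and \citet{Chu2018} and \citet{Lau2025} reduce their size. For directed graphs, \citet{Cohen2017} and \citet{Ahmadinejad2023} define spectral and singular-value approximation; see \citet{Anand2026} and \citet{Peng2026} for the most recent bounds. We take the short alternating cycles from \citet{Chu2018}. The analysis of one random update at a time by a martingale follows \citet{Kyng2016} and \citet{Kyng2017}.

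The second line estimates hitting times directly. \citet{Cohen2016} compute individual hitting times with a directed Laplacian solver and give a sketch for all commute times. \citet{Velingker2022} and \citet{Haris2025} estimate hitting times with additive error. \citet{Luxburg2014} show that in well-connected graphs they are nearly determined by the degrees, which \citet{Dinitz2015} exploit for dense regular expanders. We go beyond these results in two ways: (1) one sparse chain approximates all hitting times multiplicatively, with no assumption of expansion or reversibility; (2) we show that its size must grow with the range of the hitting times.

Section 2 presents the construction and its guarantee. Section 3 gives the lower bounds, and Section 4 lists what remains open. Appendix A contains the proofs. Appendix B gives two familiar conditions under which hitting times are polynomially bounded.

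\section{Sparsification Methods for One-Way Hitting Times}

We first specify what is to be preserved. We then assign a score to each transition and describe how transitions of low score are removed.

\subsection{A Markov chain model}

Let $P$ be an irreducible stochastic matrix on a set $V$ of $n\ge2$ states, with stationary distribution $\pi$. Write $X_0,X_1,\dots$ for the chain and $\tau_S=\min\{j\ge0:X_j\in S\}$. An \emph{arc} is a pair $(u,v)$ with $u\ne v$ and $P_{uv}>0$. The \emph{flow} of the chain is
\[
w_{uv}=\pi_uP_{uv}.
\]
Row $u$ and column $u$ of $w$ both sum to $\pi_u$, and $P$ is reversible exactly when $w$ is symmetric.

A \emph{reweighting} of $P$ is an irreducible chain $\widetilde P$ with the same stationary distribution and the same diagonal, all of whose arcs are arcs of $P$. Quantities computed from $\widetilde P$ carry a tilde. We consider two accuracy requirements.

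\subsubsection{Hitting times}

Let $H(x,S)=\E_x\tau_S$ and $H(x,t)=H(x,\{t\})$. The commute time $K(x,t)=H(x,t)+H(t,x)$ is a metric. Our first requirement is
\begin{equation}\label{goal1}
(1-\eps)H(x,t)\le\widetilde H(x,t)\le(1+\eps)H(x,t)\qquad\text{for all }x,t\in V.
\end{equation}
It implies the same accuracy for commute times, for Kemeny's constant and for the hitting time of a state from any initial distribution.

\subsubsection{Absorption probabilities}

A \emph{boundary problem} consists of a nonempty set $S\subseteq V$ and a function $f:S\to[0,1]$. Its solution is $h(x)=\E_xf(X_{\tau_S})$. Examples are the escape probability $\Pr_x(\tau_s<\tau_t)$ and the label propagation rule of \citet{Zhu2003}. Our second requirement is
\begin{equation}\label{goal2}
\max_{x\in V}|\widetilde h(x)-h(x)|\le\eps .
\end{equation}
No sparse chain satisfies \eqref{goal2} for all boundary problems at once. On the complete graph, take $S=V\setminus\{x\}$ and let $f$ indicate the neighbors that $x$ has kept. We therefore ask for a random chain, drawn without knowledge of $(S,f)$, that satisfies \eqref{goal2} with high probability.

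\subsection{A range assumption}

The size of the sparsifier depends on one parameter of the chain.

\begin{assumption}\label{range}
(Range) $P$ is irreducible and $H(x,t)\le T$ for all $x,t\in V$.
\end{assumption}

Every irreducible chain satisfies Assumption \ref{range} for some $T\ge1$, and only the logarithm of $T$ will matter. Put
\[
\Lambda=\log_2(8T),\qquad k=\lceil\log_2(2n)\rceil .
\]
The mean return time to $u$ is $1/\pi_u=1+\sum_vP_{uv}H(v,u)\le2T$. In particular $n\le2T$, and
\begin{equation}\label{logs}
k\le\Lambda,\qquad 1+\log_2(1/\pi_u)\le\Lambda,\qquad\Lambda\ge3 .
\end{equation}

\subsection{Scores of arcs}

An arc $(u,v)$ can matter for two reasons. It may be hard to bypass, which is measured by the familiar leverage $w_{uv}K(u,v)$. It may also lead to a state from which some target is much harder to reach than from $u$. To measure this, define the \emph{trap score}
\[
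\sigma(u,v)=\max_{t\ne u}\ w_{uv}K(u,t)\,\frac{\big(H(v,t)-2H(u,t)\big)_+}{H(u,t)} .
\]
It is a worst-case sensitivity in the spirit of \citet{Langberg2010}. The \emph{score} of the arc is
\[
r(u,v)=k\,w_{uv}K(u,v)+\sigma(u,v).
\]

\begin{lemma}\label{scores}
Every irreducible chain satisfies
\[
\sum_{u,v}w_{uv}K(u,v)\le2(n-1)\qquad\text{and}\qquad\sum_v\sigma(u,v)\le2\big(1+\log_2(1/\pi_u)\big)\quad\text{for each }u .
\]
\end{lemma}

The first inequality is known. The second says that taking the maximum over $n-1$ targets costs only a logarithm. By \eqref{logs}, the scores of any reweighting of $P$ sum to at most $4n\Lambda$.

\subsection{Removal of arcs}

An \emph{alternating cycle} $c$ consists of distinct tails $u_1,\dots,u_j$ and distinct heads $v_1,\dots,v_j$, with $2\le j\le k$, such that all pairs $(u_i,v_i)$ and $(u_i,v_{i-1})$ are arcs. Indices are taken modulo $j$. Let $a$ be the least flow on these $2j$ arcs. Let $D_c$ be the matrix with entry $a$ at each $(u_i,v_i)$, entry $-a$ at each $(u_i,v_{i-1})$, and zeros elsewhere.

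If $P$ is not reversible, a \emph{move} is a matrix $D=D_c$. If $P$ is reversible, a move is a matrix $D=D_c+D_c^\top$, where no state is both a tail and a head of $c$. In that case $D_c^\top$ is the matrix of a second alternating cycle on the same states.

Applying a move means replacing $w$ by $w+sD$ for a sign $s\in\{-1,1\}$. The flow stays nonnegative and keeps its diagonal, its row sums and its column sums. A symmetric flow stays symmetric. No arc is created, and for at least one of the two signs an arc disappears.

\begin{lemma}\label{supply}
Suppose a reweighting of $P$, reversible if $P$ is, has $m\ge64n$ arcs. One can find in polynomial time at least $m/(20k)$ arc-disjoint moves such that every arc they use has score at most $32n\Lambda/m$, and the chain stays irreducible when any one of them is applied with either sign.
\end{lemma}

Our procedure applies one of these moves at random and repeats.

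\begin{theorem}\label{main}
Suppose Assumption \ref{range} holds, and let $\eps,\beta\in(0,1)$. The procedure of Section \ref{implementation} uses only $P,T,\eps,\beta$, and its expected number of arithmetic operations is polynomial in $n$. For every fixed boundary problem, with probability at least $1-\beta$ it returns a reweighting $\widetilde P$ with
\[
O\big(n\,\eps^{-2}\Lambda^2\log^3n\,\log(n/\beta)\big)
\]
arcs that satisfies \eqref{goal1} and \eqref{goal2}. If $P$ is reversible, so is $\widetilde P$.
\end{theorem}

To cover $N$ boundary problems at once, replace $\beta$ by $\beta/N$. For graphs we obtain the following statement.

\begin{corollary}\label{graphs}
Consider a connected undirected graph, or a strongly connected Eulerian digraph, with $n$ vertices and weights in $\{1,\dots,W\}$. It has a reweighted subgraph of the same kind, with integer weights, the same weighted degrees and
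\[
O\big(n\,\eps^{-2}\log^4n\,\log^2(nW)\big)
\]
edges, that preserves all hitting times within a factor $1\pm\eps$ and all probabilities $\Pr_x(\tau_s<\tau_t)$ within $\eps$.
\end{corollary}

\subsection{Implementation}\label{implementation}

The complete procedure is as follows. We have not tried to optimize the constants.

\begin{list}{}{\setlength{\leftmargin}{4.5em}\setlength{\labelwidth}{4em}}
\item[\textsc{Step} 1.] Set $\ell=\ln(2n^2/\beta)$ and $m_0=\lceil2\cdot10^{10}\,nk^3\Lambda^2\ell/\eps^2\rceil$. Take $P$ as the current chain.
\item[\textsc{Step} 2.] Let $m$ be the number of arcs of the current chain. If $m\le m_0$, return it. Otherwise compute its hitting times, and report failure if one of them exceeds $2T$.
\item[\textsc{Step} 3.] Compute the scores of the current chain and the moves of Lemma \ref{supply}. Choose one move uniformly, apply it with an independent uniform sign, and go back to Step 2.
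\end{list}

\section{The Cost of Preserving Hitting Times}

The bound in Theorem \ref{main} grows with the range $T$ and with the accuracy $1/\eps$. We now show that both kinds of growth are necessary, already for undirected graphs.

\subsection{Background}

Spectral sparsifiers have $O(n/\eps^2)$ edges whatever the weights are, so one might expect the dependence on $T$ to be an artifact of the proof. But a hitting time can be dominated by a rare event, in which the walk skips past its target and is then held up for a long time. Different targets can single out different rare transitions from the same state. Our construction arranges this on a path with graded shortcuts. The layout is borrowed from lower bounds for distance oracles that avoid a failed vertex \citep{Demetrescu2008}.

\subsection{A family of graphs}\label{family}

Let $1\le q\le(n-1)/2$ be an integer and $N=n-q-1$. Set
\[
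\gamma=10^4,\qquad\delta=\gamma^{-q-1},\qquad A=2N/\delta,\qquad A'=2^{q+2}A,\qquad B=2(A')^2/\delta .
\]
For each array $\alpha\in\{0,1\}^{N\times q}$, define a weighted graph $\mathcal G_\alpha$ on the vertices $p_0,\dots,p_q$ and $x_1,\dots,x_N$:
\begin{itemize}
\item $\{p_{l-1},p_l\}$ has weight $2^lA$, for $1\le l\le q$;
\item $\{x_i,p_0\}$ has weight $1$;
\item $\{x_i,p_l\}$ has weight $\alpha_{il}\gamma^{-l}$, for $1\le l\le q$;
\item a loop adds $B$ to the weighted degree of $p_q$.
\end{itemize}
The walk leaves each vertex along an edge chosen in proportion to its weight.

\subsection{Results}

\subsubsection{Dependence on the range}

\begin{theorem}\label{lower1}
The walk on each $\mathcal G_\alpha$ satisfies Assumption \ref{range} with $\Lambda=O(q+\log n)$. Moreover:

(a) Any encoding of these graphs from which all hitting times can be recovered within a factor of two uses at least $q(n-1)/2$ bits on some graph.

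(b) Let $P$ be the walk on $\mathcal G_\alpha$ when all entries of $\alpha$ equal one. Any chain whose support is contained in that of $P$, and whose hitting times are within a factor of two of those of $P$, has at least $q(n-1)/2$ arcs.
\end{theorem}

For $q\ge\log n$, both bounds are $\Omega(n\Lambda)$. For $q=\lfloor(n-1)/2\rfloor$ they are quadratic. Hence no notion of sparsification that can always be attained with $o(n^2)$ edges, regardless of the weights, implies even a factor of two for hitting times.

\subsubsection{Dependence on the accuracy}

\begin{theorem}\label{lower2}
Let $P$ be the walk on the complete graph, where $\eps\in(0,1)$ and $n\ge1+\eps^{-2}$.

(a) Every reweighting that satisfies \eqref{goal1} has at least $n/(3\eps)$ arcs.

(b) For every random irreducible chain $\widetilde P$ on $V$ there is a boundary problem for which the following event has probability at most $29/32$: $\widetilde P$ satisfies \eqref{goal2} and has at most $n/(128\eps^2)$ arcs.
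\end{theorem}

When $T$ is polynomial in $n$, part (b) shows that Theorem \ref{main} is optimal in both $n$ and $\eps$, up to powers of $\log n$.

\section{Conclusion}

We have shown that all one-way hitting times of a Markov chain survive sparsification to $n\cdot\mathrm{polylog}(T)/\eps^2$ transitions, and that a logarithmic dependence on $T$ is unavoidable. The result needs neither reversibility nor rapid mixing. It covers all undirected and Eulerian graphs with polynomially bounded weights.

Three questions are not settled here. For constant $\eps$, and up to powers of $\log n$, the worst-case size lies between $n\Lambda$ and $n\Lambda^2$. If only \eqref{goal1} is required, the right dependence on the accuracy lies between $1/\eps$ and $1/\eps^2$. Finally, our procedure recomputes all hitting times in every round, so it runs in polynomial rather than nearly linear time.

\appendix
\numberwithin{equation}{section}

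\section{Proofs of Results}

We use three standard facts; see \citet{Aldous2002} and \citet{Levin2017}.
\begin{itemize}
\item In an irreducible chain started at $u$, the expected number of visits to $u$ before $\tau_v$, for $v\ne u$, is $1/\Pr_u(\tau_v<\tau_u^+)=\pi_uK(u,v)$. Here $\tau_u^+$ is the first return time.
\item (Dirichlet's principle.) In a connected network with conductances $c_{yz}$ and effective resistance $R$, every function $\xi$ satisfies $\sum_{\{y,z\}}c_{yz}(\xi(y)-\xi(z))^2\ge(\xi(u)-\xi(v))^2/R(u,v)$.
\item (Foster's theorem.) In such a network, $\sum_{\{y,z\}}c_{yz}R(y,z)=n-1$.
\end{itemize}

Let $L=\operatorname{diag}(\pi)-w$. For a nonempty set $S$, put $U=V\setminus S$ and define the Green matrix
\[
G(x,u)=\pi_u^{-1}\,\E_x\#\{j<\tau_S:X_j=u\}.
\]
It vanishes outside $U\times U$, and on $U\times U$ it is the inverse of the submatrix $L_{UU}$. For $S=\{v\}$, the first fact reads $G(u,u)=K(u,v)$. The time reversal of the chain has flow $w^\top$ and Green matrix $G^\top$, so it has the same commute times.

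\begin{lemma}\label{green}
For all states $x,x',u,u'$ and all $s\in S$,
\begin{align}
G(x,u)&=\Pr\nolimits_x(\tau_u<\tau_S)\,G(u,u)\le K(u,s),\label{g1}\\
G(x,u)-G(x,u')&\le\Pr\nolimits_x(\tau_u<\tau_S)\,K(u,u'),\label{g2}\\
|G(x,u)-G(x',u)|&\le K(x,x').\label{g3}
\end{align}
\end{lemma}

\begin{proof}
The equality in \eqref{g1} is the strong Markov property. The inequality holds because $\tau_S\le\tau_s$.

Splitting the visits to $u$ at time $\tau_{u'}$ gives $G(u,u)\le K(u,u')+G(u',u)$. For the time reversal this reads $G(u,u)\le K(u,u')+G(u,u')$. With $p=\Pr_x(\tau_u<\tau_S)$, we have $G(x,u)=pG(u,u)$ and $G(x,u')\ge pG(u,u')$. This proves \eqref{g2}. Applying \eqref{g2} to the time reversal gives \eqref{g3}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{scores}]
Let $R$ be the effective resistance for the conductances $(w_{yz}+w_{zy})/2$. Fix $u\ne v$, take $S=\{v\}$ and let $\xi=G(\cdot,u)$. Then $\xi(v)=0$, $\xi(u)=K(u,v)$, and $(L\xi)(y)=\mathbf 1\{y=u\}$ for $y\ne v$. Since $w$ has equal row and column sums,
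\[
K(u,v)=\xi^\top L\xi=\frac12\sum_{y,z}w_{yz}(\xi(y)-\xi(z))^2\ge\frac{K(u,v)^2}{R(u,v)} .
\]
This gives the known comparison (see \citealp{Gaudilliere2014})
\begin{equation}\label{KR}
K(u,v)\le R(u,v).
\end{equation}
The first claim now follows from Foster's theorem.

For the second claim, fix $u$. For $t\ne u$ let
\[
\omega(t)=\E_u\min(\tau_t,\tau_u^+)=1+\sum_vP_{uv}H(v,\{u,t\}),
\]
so that $1\le\omega(t)\le1/\pi_u$. From $H(u,t)=\omega(t)+\Pr_u(\tau_u^+<\tau_t)H(u,t)$ we get $H(u,t)=\omega(t)\pi_uK(u,t)$. Therefore
\[
\sigma(u,v)=\max_{t\ne u}\ P_{uv}\,\frac{\big(H(v,t)-2H(u,t)\big)_+}{\omega(t)} .
\]
Divide the targets into the classes $\mathcal T_j=\{t\ne u:2^j\le\omega(t)<2^{j+1}\}$. At most $1+\log_2(1/\pi_u)$ classes are nonempty.

Fix a nonempty class $\mathcal T_j$, and let $\nu$ be the law of the first state of $\mathcal T_j$ visited by the chain started at $u$. For $t\in\mathcal T_j$, the strong Markov property gives $\sum_s\nu(s)H(s,t)\le H(u,t)$. Stopping on $\{u,s\}$ shows that, for all $v$ and $s$,
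\[
H(v,t)\le H(v,\{u,s\})+H(u,t)+H(s,t).
\]
Averaging over $s$ with respect to $\nu$ yields
\[
\big(H(v,t)-2H(u,t)\big)_+\le\sum_s\nu(s)H(v,\{u,s\})\qquad\text{for all }t\in\mathcal T_j .
\]
The right side does not depend on $t$. Hence
\[
\sum_v\max_{t\in\mathcal T_j}P_{uv}\frac{\big(H(v,t)-2H(u,t)\big)_+}{\omega(t)}\le2^{-j}\sum_s\nu(s)\,\omega(s)\le2 .
\]
Summing over the classes completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{supply}]
Reserve at most $2n$ arcs that form a strongly connected spanning subgraph, for instance an in-tree and an out-tree with a common root. Call an arc \emph{eligible} if it is not reserved and its score is at most $32n\Lambda/m$. Moves that use only eligible arcs keep the chain irreducible. The scores sum to at most $4n\Lambda$, so at most $m/8+m/32<m/6$ arcs are ineligible.

If $P$ is not reversible, keep all eligible arcs. If $P$ is reversible, at least $m/3$ of the $m/2$ undirected edges are eligible in both directions. Greedily split $V$ into two sides so that at least $m/6$ of these edges cross, and keep the crossing edges, oriented from the first side to the second. In both cases at least $m/6$ arcs are kept.

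View the kept arcs as the edges of a bipartite graph on $2n$ vertices, with one copy of $V$ for tails and one for heads. Suppose this graph has more than $4n$ edges. Deleting vertices of degree at most two, one at a time, leaves a nonempty subgraph of minimum degree at least three. Breadth-first search in that subgraph finds a cycle of length at most $2k$, since otherwise it would reach more than $2^k\ge2n$ vertices. This is an alternating cycle. Remove its edges and repeat.

At most $4n\le m/16$ edges remain at the end. The cycles therefore cover at least $m/6-m/16\ge m/10$ arcs, and there are at least $m/(20k)$ of them. In the reversible case the reversed arcs run from the second side to the first, so the moves are still arc-disjoint.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We treat \eqref{goal1} and \eqref{goal2} together. A \emph{potential} is a function of one of two types:
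\begin{itemize}
\item $\varphi=1+H(\cdot,t)$, with $S=\{t\}$ and $\kappa=1$;
\item $\varphi=1+h$ for a boundary problem $(S,f)$, with $\kappa=0$.
\end{itemize}
In both cases $\varphi\ge1$, the values of $\varphi$ on $S$ are at most $2$ and do not depend on the chain, and $L\varphi=\kappa\pi$ on $U$. For $u\in U$ and all $y,v$ we also have
\begin{align}
\Pr\nolimits_y(\tau_u<\tau_S)\,\varphi(u)&\le\varphi(y),\label{p1}\\
w_{uv}G(u,u)\big(\varphi(v)-2\varphi(u)\big)_+&\le\sigma(u,v)\,\varphi(u).\label{p2}
\end{align}
Here \eqref{p1} follows from the strong Markov property. For the first type, \eqref{p2} follows from $G(u,u)=K(u,t)$ and the definition of $\sigma$. For the second type its left side is zero, because $1\le\varphi\le2$.

The proof has five steps. Steps 1--4 concern a single round. There, all quantities refer to the current chain, which has $m>m_0$ arcs and hitting times at most $2T$. We fix a potential $\varphi$ and a state $x\in U$, and write $g=G(x,\cdot)$.

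\medskip
\noindent\underline{Step 1} We bound a weighted energy of $\varphi$ and $g$. Define
\[
\mathcal E(u,v)=g(u)\big(\sqrt{\varphi(v)}-\sqrt{\varphi(u)}\big)^2+\varphi(v)\big(\sqrt{g(u)}-\sqrt{g(v)}\big)^2 .
\]
We claim that
\begin{equation}\label{energy}
\sum_{u,v}w_{uv}\,\mathcal E(u,v)\le3\Lambda\,\varphi(x).
\end{equation}
The argument is a discrete relative of the logarithmic energy estimates for positive superharmonic functions.

Let $M=4T$. Both $\varphi$ and $g$ take values in $[0,M]$, the latter by \eqref{g1}. Put $\Phi(z)=z\ln(z/M)-z$, with $\Phi(0)=0$. Then $\Phi\le0$ and $\Phi'\le0$ on $(0,M]$. For $y>0$ and $z\ge0$, the inequality $\ln\sqrt{y/z}\le\sqrt{y/z}-1$ (with the case $z=0$ checked directly) gives
\begin{equation}\label{bregman}
\big(\sqrt z-\sqrt y\big)^2\le z\ln(z/y)-z+y=\Phi(z)-\Phi(y)-\Phi'(y)(z-y).
\end{equation}
Note also that $(g^\top L)(v)=\mathbf 1\{v=x\}$ for $v\in U$, and $(g^\top L)(v)\le0$ for $v\in S$.

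Consider the first term of $\mathcal E$. For $u\in U$, \eqref{bregman} and $(L\varphi)(u)\ge0$ give
\[
\sum_vw_{uv}\big(\sqrt{\varphi(v)}-\sqrt{\varphi(u)}\big)^2\le-(L\,\Phi(\varphi))(u)+\Phi'(\varphi(u))\,(L\varphi)(u)\le-(L\,\Phi(\varphi))(u).
\]
Multiply by $g(u)$ and sum over $u$. The first term contributes at most
\[
-g^\top L\,\Phi(\varphi)\le-\Phi(\varphi(x))\le(1+\ln M)\,\varphi(x).
\]

For the second term, define a vector on $U$ by
\[
b(u)=(L_{UU}\varphi_U)(u)=\kappa\pi_u+\sum_{s\in S}w_{us}\varphi(s).
\]
Then $b\ge0$, $\sum_ub(u)\le3$ and $\sum_ug(u)b(u)=\varphi(x)$. Since $g$ vanishes on $S$, the pairs with $v\in S$ contribute $\sum_ug(u)\sum_{s\in S}w_{us}\varphi(s)\le\varphi(x)$.

If $v\in U$ and $g(v)>0$, then \eqref{bregman} gives
\[
\sum_uw_{uv}\big(\sqrt{g(u)}-\sqrt{g(v)}\big)^2\le-(\Phi(g)^\top L)(v)+\Phi'(g(v))\,(g^\top L)(v)\le-(\Phi(g)^\top L)(v).
\]
If $v\in U$ and $g(v)=0$, then $v\ne x$ and $g(u)=0$ whenever $w_{uv}>0$. The leftmost and rightmost expressions are then both zero. Multiply by $\varphi(v)$ and sum over $v\in U$. Since $\Phi(g)$ vanishes on $S$ and $|\Phi(z)|\le(1+\ln M)z+1/e$, these pairs contribute at most
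\[
\sum_{u\in U}|\Phi(g(u))|\,b(u)\le(1+\ln M)\,\varphi(x)+3/e .
\]
The total is at most $(3+2\ln M)\varphi(x)+3/e$. This is at most $3\Lambda\varphi(x)$, because $\varphi(x)\ge1$, $\ln M=(\Lambda-1)\ln2$ and $\Lambda\ge3$.

\medskip
\noindent\underline{Step 2} We charge each alternating cycle $c$ to the energy of its arcs. Write $\osc\xi$ for the maximum minus the minimum of $\xi$ over all tails and heads of $c$, and put
\[
Q_c=a\sum_i|g(u_i)-g(u_{i+1})|\,\min\{\varphi(v_i),\osc\varphi\}.
\]
We claim that
\begin{equation}\label{cycle}
Q_c\le16k\sum_{(u,v)\in c}w_{uv}\,\mathcal E(u,v).
\end{equation}

Let $z(u,v)=\sqrt{g(u)\varphi(v)}$. Walk once around the cycle in the order $u_1,v_1,u_2,v_2,\dots$. Record $z(y,y)$ at each state $y$ and $z(u,v)$ at each arc $(u,v)$. This gives a closed sequence with at most $4k$ increments. The squares of the two increments next to an arc $(u,v)$ sum to $\mathcal E(u,v)$. Let $\rho$ be the sum of the absolute increments and $Z$ the largest term. Then
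\[
\rho^2\le4k\sum_{(u,v)\in c}\mathcal E(u,v)
\]
by the Cauchy--Schwarz inequality, and
\[
\sum_i|g(u_i)-g(u_{i+1})|\,\varphi(v_i)=\sum_i\big|z(u_i,v_i)^2-z(u_{i+1},v_i)^2\big|\le2Z\rho .
\]

If $\rho\ge Z/2$, this gives $Q_c\le4a\rho^2$. Suppose instead that $\rho<Z/2$. Since the sequence is closed, all its terms are at least $Z-\rho/2>3Z/4$. Across each arc $(u,v)$ of $c$ we then have
\[
|\ln\varphi(v)-\ln\varphi(u)|=2\,|\ln z(u,v)-\ln z(u,u)|\le\frac{8}{3Z}\,|z(u,v)-z(u,u)| .
\]
The oscillation on a closed walk is at most half of the total variation, so $\osc\ln\varphi\le4\rho/(3Z)<2/3$. As $e^y-1\le3y/2$ on $[0,2/3]$, we obtain $\osc\varphi\le(2\rho/Z)\,\varphi(v_i)$ for every $i$. Again $Q_c\le a\,(2\rho/Z)\,2Z\rho=4a\rho^2$. Since $a\le w_{uv}$ on every arc of $c$, \eqref{cycle} follows.

\medskip
\noindent\underline{Step 3} We bound the effect of one move $D$ from Lemma \ref{supply}. Put
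\[
\lambda=32n\Lambda/m,\qquad\eta=16k\lambda .
\]
Since $m>m_0$, we have $\eta\le1/4$. Write $\|\xi\|=\max_y|\xi(y)|/\varphi(y)$. We first show that every function $\xi$ satisfies
\begin{equation}\label{contract}
\|GD\xi\|\le\eta\|\xi\|,\qquad\osc(GD\xi)\le\eta\osc\xi .
\end{equation}
A move consists of at most two alternating cycles on the same states. It is therefore enough to prove \eqref{contract} for one cycle $c$, with $\eta/2$ in place of $\eta$.

Let $\Delta$ be the largest commute time between two states of $c$. The triangle inequality gives
\[
a\Delta\le\sum_{(u,v)\in c}w_{uv}K(u,v)\le2\lambda .
\]
For every state $y$,
\begin{equation}\label{GD}
(GD_c\xi)(y)=a\sum_iG(y,u_i)\big(\xi(v_i)-\xi(v_{i-1})\big).
\end{equation}
By \eqref{g3}, $\osc(GD_c\xi)\le ka\Delta\osc\xi\le2k\lambda\osc\xi$. This proves the second bound.

For the first bound, note that the differences $\xi(v_i)-\xi(v_{i-1})$ sum to zero. We may thus subtract $G_{\min}=\min_iG(y,u_i)$ from each coefficient in \eqref{GD}, which gives
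\[
|(GD_c\xi)(y)|\le\|\xi\|\sum_{(u,v)\in c}a\,\big(G(y,u)-G_{\min}\big)\,\varphi(v).
\]
Terms with $u\in S$ vanish. For $u\in U$, let $p=\Pr_y(\tau_u<\tau_S)$. By \eqref{g1} and \eqref{g2},
\[
G(y,u)-G_{\min}\le p\min\{\Delta,G(u,u)\}.
\]
Now write $\varphi(v)\le2\varphi(u)+(\varphi(v)-2\varphi(u))_+$, and apply \eqref{p2} and then \eqref{p1}:
\[
a\,\big(G(y,u)-G_{\min}\big)\,\varphi(v)\le p\,\big(2a\Delta+\sigma(u,v)\big)\varphi(u)\le5\lambda\,\varphi(y).
\]
More precisely, summing the middle expression over the at most $2k$ arcs of $c$ gives at most
\[
\Big(4ka\Delta+\sum_{(u,v)\in c}\sigma(u,v)\Big)\varphi(y)\le4\sum_{(u,v)\in c}r(u,v)\,\varphi(y)\le8k\lambda\,\varphi(y).
\]
Since $8k\lambda=\eta/2$, this proves \eqref{contract}.

Let $\varphi'$ be the potential after the move with sign $s$, and let $\psi=\varphi'-\varphi$. Then $\psi=0$ on $S$, and $(L-sD)\varphi'=\kappa\pi=L\varphi$ on $U$. Hence
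\begin{equation}\label{resolvent}
\psi=s\,GD\varphi+s\,GD\psi .
\end{equation}
By \eqref{contract} and $\eta\le1/4$,
\begin{equation}\label{psi}
\|\psi\|\le2\eta,\qquad\osc\psi\le2\eta\osc\varphi .
\end{equation}

Let $y_0$ minimize $\varphi$ over the states of the move. For every state $v$ of the move,
\[
|\varphi(v)-\varphi(y_0)|\le\min\{\varphi(v),\osc\varphi\},\qquad|\psi(v)-\psi(y_0)|\le4\eta\min\{\varphi(v),\osc\varphi\}.
\]
The vector $g^\top D_c$ has entries $a(g(u_i)-g(u_{i+1}))$ at the heads $v_i$, and these entries sum to zero. Let $Q$ be the sum of $Q_c$ over the one or two cycles of the move. It follows that $|g^\top D\varphi|\le Q$ and $|g^\top D\psi|\le4\eta Q$, for either sign. Evaluate \eqref{resolvent} at $x$. Its first term has mean zero over the sign, so
\begin{equation}\label{onemove}
|\psi(x)|\le2Q,\qquad|\E_s\psi(x)|\le4\eta Q .
\end{equation}

\medskip
\noindent\underline{Step 4} We average over the move. Let $y=\psi(x)/\varphi(x)$ and
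\[
Y=\ln(1+y)=\ln\varphi'(x)-\ln\varphi(x).
\]
By \eqref{psi} and \eqref{onemove}, $|y|\le2\eta\le1/2$ and $y^2\le4\eta Q/\varphi(x)$. In this range $|Y|\le2|y|$ and $|Y-y|\le y^2$. Therefore
\[
|Y|\le4\eta,\qquad|\E_sY|\le8\eta Q/\varphi(x),\qquad\E_sY^2\le16\eta Q/\varphi(x).
\]
The moves are arc-disjoint, and there are at least $m/(20k)$ of them. By \eqref{energy} and \eqref{cycle}, the average of $Q/\varphi(x)$ over the moves is at most $960k^2\Lambda/m$. Recall that $\eta=512nk\Lambda/m$, and put $C_1=10^7nk^3\Lambda^2$. Conditionally on the current chain, we obtain
\begin{equation}\label{round}
|Y|\le\frac{2048\,nk\Lambda}{m},\qquad|\E Y|\le\frac{C_1}{m^2},\qquad\E Y^2\le\frac{C_1}{m^2}.
\end{equation}

\medskip
\noindent\underline{Step 5} We combine the rounds. Each round deletes an arc with conditional probability at least $1/2$. The expected number of rounds is thus at most $2n^2$, and each round takes polynomially many operations.

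Let $\varphi_i$ be the potential after $i$ rounds and $\mathsf m_i$ the number of arcs, both held fixed once the procedure stops. Put
\[
\theta=8\ell/\eps\ge1,\qquad C_2=22\,\theta^2C_1 .
\]
The choice of $m_0$ ensures that $C_2\le\ell m_0\le m_0^2$. By \eqref{round}, it also ensures that $\theta|Y|\le1$ in every round. Fix $\zeta\in\{-1,1\}$ and define
\[
\mathcal Z_i=\exp\Big(\zeta\theta\ln\frac{\varphi_i(x)}{\varphi_0(x)}-\frac{C_2}{\max(\mathsf m_i,m_0)}\Big).
\]

Consider a round that starts with $m>m_0$ arcs. Since $e^z\le1+z+z^2$ for $|z|\le1$, \eqref{round} gives $\E e^{\zeta\theta Y}\le1+2\theta^2C_1/m^2$. If an arc is deleted, the second term in the exponent falls by at least $C_2/m^2$, and $e^{-C_2/m^2}\le1-C_2/(2m^2)$. This has probability at least $1/2$, and $e^{\zeta\theta Y}\ge1/e$ always. Hence, conditionally on the past,
\[
\E\,\frac{\mathcal Z_{i+1}}{\mathcal Z_i}\le1+\frac{2\theta^2C_1}{m^2}-\frac{C_2}{4e\,m^2}\le1 .
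\]
So $\mathcal Z_i$ is a nonnegative supermartingale with $\mathcal Z_0\le1$.

If $\zeta\ln(\varphi_i(x)/\varphi_0(x))\ge\eps/4$ for some $i$, then $\mathcal Z_i\ge e^{2\ell-\ell}=e^\ell$. By Ville's maximal inequality, this has probability at most $e^{-\ell}=\beta/(2n^2)$.

Take a union bound over the two values of $\zeta$, the $n(n-1)$ pairs $x\ne t$, and the at most $n$ starting states of the given boundary problem. With probability at least $1-\beta$, all these potentials satisfy
\[
|\varphi_i(x)-\varphi_0(x)|\le(e^{\eps/4}-1)\,\varphi_0(x)\le\tfrac12\eps\,\varphi_0(x)\qquad\text{for all }i .
\]
For the first type, $\varphi_0(x)=1+H(x,t)\le2H(x,t)$, so \eqref{goal1} holds after every round. In particular, no hitting time exceeds $2T$ and the procedure does not report failure. For the second type, $\varphi_0\le2$, so \eqref{goal2} holds. The returned chain has at most $m_0$ arcs, as required.
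\end{proof}

\begin{proof}[Proof of Corollary \ref{graphs}]
By Lemma \ref{primitive}, we may take $T=2n^3W$. Apply Theorem \ref{main} with $\beta=1/(2n^2)$, and take a union bound over the boundary problems with $S=\{s,t\}$, $f(s)=1$ and $f(t)=0$. The flow of an arc is its weight divided by the total weight of all arcs. A move preserves the weighted degrees, and it only adds or subtracts one of the current weights. The weights therefore remain integers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower1}]
Let $R$ be the effective resistance in $\mathcal G_\alpha$. It is at most $2$ between any two vertices, and at most $1/A$ between two vertices of the path $p_0,\dots,p_q$. Without the loop, the weighted degrees sum to at most $A'$. Every commute time is thus at most $2(A'+B)$, which gives $\Lambda=O(q+\log n)$.

Fix $j\in\{0,\dots,q-1\}$. Let $\Gamma(y,u)$ be the expected number of visits to $u$ from $y$ before $\tau_{p_j}$, divided by the weighted degree $\deg u$. Put $h(y)=\Pr_y(\tau_{p_q}<\tau_{p_j})$ and $R_j=R(p_q,p_j)\ge1/A'$. Then
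\[
H(y,p_j)=\sum_u\Gamma(y,u)\deg u,\qquad\Gamma(y,u)\le R(u,p_j),\qquad\Gamma(y,p_q)=h(y)R_j .
\]
Separating the contribution of the loop, we find that $\bar H(y)=H(y,p_j)/(BR_j)$ satisfies
\begin{equation}\label{barH}
h(y)\le\bar H(y)\le h(y)+\delta .
\end{equation}
Note also that $1/(BR_j)\le\delta$.

On the path alone, the probability of reaching $p_q$ before $p_j$ from $p_l$ is zero if $l\le j$. If $l>j$, it equals $\sum_{i=j+1}^l2^{-i}\big/\sum_{i=j+1}^q2^{-i}\ge1/2$. The edges between the path and the vertices $x_i$ have total weight at most $2N$. From a vertex of the path, the expected number of steps off the path before $\tau_{p_j}$ is thus at most $2N/A=\delta$. Coupling the two walks until the first such step shows that $h(p_l)$ is within $\delta$ of its value on the path alone. With \eqref{barH}, this gives
\begin{equation}\label{path}
\bar H(p_l)\le2\delta\ \ (l\le j),\qquad\tfrac13\le\bar H(p_l)\le2\ \ (l>j),\qquad1\le\bar H(p_q)\le2 .
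\end{equation}

The value $h(x_i)$ is the average of the values $h(p_l)$ with weights $1$ and $\alpha_{il}\gamma^{-l}$, whose sum lies in $[1,1.001]$. In particular, $\bar H(x_i)\le2\delta+\sum_{l>j}\alpha_{il}\gamma^{-l}$. Since $\delta\le\gamma^{-j-2}$ and $h(p_{j+1})\ge1/2-\delta$, we obtain
\begin{equation}\label{bits}
\begin{aligned}
\bar H(x_i)&\le4\gamma^{-j-2}&&\text{if }\alpha_{i,j+1}=0,\\
\tfrac13\gamma^{-j-1}\le\bar H(x_i)&\le2\gamma^{-j-1}&&\text{if }\alpha_{i,j+1}=1 .
\end{aligned}
\end{equation}

(a) Estimate $H(x_i,p_j)/H(p_q,p_j)$ from approximations within a factor of two. By \eqref{path} and \eqref{bits}, the estimate is at most $16\gamma^{-j-2}$ if $\alpha_{i,j+1}=0$, and at least $\gamma^{-j-1}/24$ otherwise. These ranges are disjoint, so the encoding determines $\alpha$. It must use at least $Nq\ge q(n-1)/2$ bits on some graph.

(b) Let $\widetilde P$ be such a chain. Fix $i$ and put $s_j=\sum_{l>j}\widetilde P_{x_ip_l}$. Divide the identity
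\[
\widetilde H(x_i,p_j)=1+\sum_l\widetilde P_{x_ip_l}\,\widetilde H(p_l,p_j)
\]
by $BR_j$. Then \eqref{path} and \eqref{bits} give
\[
\tfrac16\gamma^{-j-1}\le5\delta+4s_j\qquad\text{and}\qquad\tfrac16s_j\le4\gamma^{-j-1}.
\]
Hence $\gamma^{-j-1}/25\le s_j\le24\gamma^{-j-1}$ for $0\le j<q$. It follows that $s_0>s_1>\dots>s_{q-1}>s_q=0$. All $Nq$ arcs $(x_i,p_l)$ with $l\ge1$ are therefore present.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower2}]
(a) Here $H(x,t)=n-1$ for $x\ne t$. Conditioning on the first step and using \eqref{goal1} gives
\[
(1-\eps)(n-1)\le\widetilde H(x,t)\le1+(1-\widetilde P_{xt})(1+\eps)(n-1).
\]
So $\widetilde P_{xt}\le2\eps+1/(n-1)\le3\eps$. The diagonal is zero, so at least $1/(3\eps)$ arcs leave each state.

(b) Choose $x$ uniformly, let $S=V\setminus\{x\}$, and let $f$ take independent uniform values in $\{0,1\}$. Fix a chain $\widetilde P$ with at most $n/(128\eps^2)$ arcs. With probability at least $1/2$, the number $d$ of arcs leaving $x$ satisfies $d\le1/(64\eps^2)\le(n-1)/2$.

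In that case let $\mu$ be the law of the first state other than $x$ visited from $x$ under $\widetilde P$, and put $\xi_v=\mu(v)-1/(n-1)$ for $v\in S$. Then
\[
\sum_v\xi_v=0,\qquad\|\xi\|_2^2\ge\frac1d-\frac1{n-1}\ge32\eps^2 .
\]
The error at $x$ is $|J|/2$, where $J=\sum_v\xi_v(2f(v)-1)$. We have $\E J^2=\|\xi\|_2^2$ and $\E J^4\le3\|\xi\|_2^4$. By the Paley--Zygmund inequality, $|J|\ge\|\xi\|_2/2$ with probability at least $3/16$, and then the error is at least $\sqrt2\,\eps$.

Thus every chain with this few arcs violates \eqref{goal2} with probability at least $3/32$ over $(S,f)$. Averaging over $\widetilde P$ proves the claim.
\end{proof}

\section{Primitive Conditions}

Assumption \ref{range} can be checked without computing any hitting time. We record two sufficient conditions, writing $\pi_{\min}=\min_u\pi_u$.

\begin{condition}[undirected and Eulerian graphs]\label{c1}
$P$ is the random walk on a strongly connected digraph with weights in $[1,W]$, in which the weighted in-degree of each vertex equals its weighted out-degree. Connected undirected graphs are a special case.
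\end{condition}

\begin{condition}[chains with bounded mixing time]\label{c2}
$P$ is irreducible, and for some integer $J\ge1$ every row of $P^J$ is within total variation distance $1/4$ of $\pi$.
\end{condition}

\begin{lemma}\label{primitive}
Assumption \ref{range} holds with $T=2n^3W$ under Condition \ref{c1}, and with $T=2J\lceil\log_2(2/\pi_{\min})\rceil/\pi_{\min}$ under Condition \ref{c2}.
\end{lemma}

\begin{proof}
Under Condition \ref{c1}, every arc has flow at least $1/(n^2W)$. In the network of \eqref{KR}, any two states are joined by fewer than $n$ edges, each of resistance at most $2n^2W$. Hence $H\le K\le2n^3W$.

Under Condition \ref{c2}, the total variation distance after $lJ$ steps is at most $2^{-l}$ \citep[Section 4.5]{Levin2017}. Take $l=\lceil\log_2(2/\pi_{\min})\rceil$. Each block of $lJ$ steps then ends at a given target with conditional probability at least $\pi_{\min}/2$, and the bound follows.
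\end{proof}

\end{document}
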